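\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\pro}[2]{\langle #1,#2\rangle}
\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\P{{\mathbb P}}
\def\conv{{\rm conv}}\def\vol{{\rm Vol}}\def\one{{\bf 1}}\def\eps{\varepsilon}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmAs}{Theorem A'}\newtheorem*{thmBs}{Theorem B'}\newtheorem*{thmCs}{Theorem C'}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Hodge numbers and volumes of dual reflexive polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\ge5$ we determine the maximum of $h^{1,1}+h^{d-2,1}$ over the Calabi--Yau
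hypersurfaces defined by $d$-dimensional reflexive polytopes. Exactly three polytopes attain it.
As a consequence, $1\,820\,448$ is the largest Euler number of a toric hypersurface Calabi--Yau
fourfold. We also determine the limit of the rescaled plot of these two Hodge numbers as
$d\to\infty$: it is a square with two segments attached. The same method gives the sharp upper
bounds on the sum and on the product of the volumes of dual reflexive polytopes. The latter was
conjectured by Nill. No classification of reflexive polytopes is used.
\end{abstract}

\section*{Introduction}

This paper is about how large a reflexive polytope and its dual can be at the same time.
We describe the question from three sides.

\smallskip
\textbf{Convex and discrete geometry:}
The normalized areas of a reflexive polygon and its dual add up to $12$. In higher dimensions Nill
\cite{Nil07} found the largest volume of a reflexive simplex $P$ and the largest value of
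$\vol(P)\vol(P^*)$. He suggested that the second bound holds for all reflexive polytopes
\cite[after Thm.~C']{Nil07}. It was extended to wider classes of simplices in \cite{AKN15,Bae23},
while Balletti, Kasprzyk and Nill \cite{BKN22} extended the first bound to all reflexive polytopes.
Their result leaves a factor of about four in the product. For $d\ge5$ we prove the sharp bound on
the \emph{sum} $\vol(P)+\vol(P^*)$, which implies the conjectured bound on the product (Thm.~B).

\smallskip
\textbf{Algebraic and toric geometry:}
Dual reflexive polytopes define mirror families of Calabi--Yau hypersurfaces \cite{Bat94}.
For $d=4$, the classification of Kreuzer and Skarke \cite{KS00} produced the well-known plot of
Hodge numbers, whose top line $h^{1,1}+h^{2,1}=502$ contains three points. For $d=5$ there is no
classification; already the relevant weight systems number more than $3\cdot10^{11}$ \cite{SS19}.
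The largest known Euler number of a Calabi--Yau fourfold is $1\,820\,448$ \cite{KLRY98}.
Esser, Totaro and Wang \cite[Sect.~5]{ETW22} described the analogues of the three extreme threefolds
in every dimension. They conjectured that these have the largest sum of orbifold Betti numbers,
which would make $1\,820\,448$ the maximum for fourfolds.

We prove that these three families, and no other toric hypersurfaces, maximize $h^{1,1}+h^{d-2,1}$
for every $d\ge5$. This gives the predicted bound on the Euler number for all toric hypersurface
fourfolds (Thm.~A'). We also find the shape of the whole Hodge plot in high dimensions (Thm.~C').

\smallskip
\textbf{Elementary number theory:}
The barycentric coordinates of the unique interior lattice point of a lattice simplex satisfy the
same product--sum inequalities as unit fractions with sum one \cite{Ave12}. We exploit them through
a lemma of Izhboldin and Kurliandchik \cite{IK95}, as in \cite{Nil07,AKN15}, and through
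majorization, as in \cite{Sou05}. What we need in addition is a stability statement: nearly extremal
coordinates force the Sylvester simplex exactly (Prop.~\ref{gap}).

\smallskip
\textbf{Organization of the paper:}
Sections 1 and 2 state the results. Section 3 contains the arithmetic. In Section 4 we bound the
Hodge number, including its non-polynomial part, in terms of any circumscribed polytope with
integral dual. In Section 5 we show that a large reflexive polytope contains a long segment.
In Section 6 this segment is used to estimate both the polytope and its dual. Section 7 completes
the proofs.

\smallskip
\textbf{Remark:}
We do not bound the full sum of Betti numbers. We also do not treat dimensions $d\le4$, where the
inequalities of Theorems A and B are finite questions about the known lists.

\section{The main results, convex-geometric}

\emph{We always assume $d\ge5$.}

Let $M,N$ be dual lattices of rank $d$. If a polytope $P\subset M_\R$ has $0$ in its interior, its
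dual is $P^*=\{n\in N_\R:\pro mn\ge-1\text{ for all }m\in P\}$. We call $P$ \emph{reflexive} if $P$
and $P^*$ are lattice polytopes. Volumes are normalized so that unimodular simplices have volume
one. We write $l(K)$ and $l^\circ(K)$ for the number of lattice points in $K$ and in its relative
interior. Let $\N=\{0,1,\dots\}$ and $\one=(1,\dots,1)$.

\begin{definition}
For a reflexive polytope $P$ put
\[h(P)=l(P)-d-1-\sum_{\dim F=d-1}l^\circ(F)+\sum_{\dim F=d-2}l^\circ(F)\,l^\circ(F^*),\]
where $F$ runs over faces of $P$, and $F^*$ is the dual face of $P^*$.
\end{definition}

\begin{definition}
Let $t_0=1$, $y_n=t_n+1$ and $t_{n+1}=t_ny_n$. Thus $(y_n)=(2,3,7,43,\dots)$ is the Sylvester
sequence, and $\sum_{i<n}1/y_i=1-1/t_n$. Put
\begin{align*}
S_n&=\conv(0,y_0e_0,\dots,y_{n-1}e_{n-1})\subset\R^n,\\
S'_d&=\conv(0,y_0e_0,\dots,y_{d-2}e_{d-2},2t_{d-1}e_{d-1})\subset\R^d.
\end{align*}
With $\one$ as origin these simplices are reflexive, and $S_n$ is self-dual of volume $t_n$
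\cite{Nil07}. We set $H_d=h(S_d)$.
\end{definition}

For instance $H_5=151\,700$, see Example \ref{ex}.

\begin{thmA}
Every $d$-dimensional reflexive polytope $P$ satisfies
\[h(P)+h(P^*)\le2H_d,\]
with equality iff $P$ is isomorphic to $S_d$, $S'_d$ or $(S'_d)^*$.
\end{thmA}

\begin{thmB}
Every $d$-dimensional reflexive polytope $P$ satisfies
\[\vol(P)+\vol(P^*)\le2t_d,\]
with equality for the same three polytopes. Consequently $\vol(P)\vol(P^*)\le t_d^2$, with equality
iff $P\cong S_d$.
\end{thmB}

Most of the triangle allowed by these inequalities near its two acute corners is empty. Let
\[\mathcal L=[0,1]^2\ \cup\ \big([0,2]\times\{0\}\big)\ \cup\ \big(\{0\}\times[0,2]\big).\]

\begin{thmC}
Let $P$ run over the $d$-dimensional reflexive polytopes. As $d\to\infty$, the sets
$\{(h(P),h(P^*))/H_d\}$ and $\{(\vol(P),\vol(P^*))/t_d\}$ both converge to $\mathcal L$ in the
Hausdorff metric.
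\end{thmC}

\section{The main results, algebro-geometric}

Let $X$ be a $d$-dimensional Gorenstein toric Fano variety with anticanonical polytope $P$, and let
$X^*$ be the one with polytope $P^*$. Let $Y\subset X$ be a generic anticanonical hypersurface.
Hodge and Euler numbers are the stringy ones; they are those of a crepant resolution whenever one
exists. By \cite{Bat94,BD96},
\[h^{d-2,1}(Y)=h(P),\qquad h^{1,1}(Y)=h(P^*),\qquad (-K_X)^d=\vol(P).\]
The simplices $S_d$ and $S'_d$ correspond to the weighted projective spaces
\[X_d=\P\Big(\frac{t_d}{y_0},\dots,\frac{t_d}{y_{d-1}},1\Big),\qquad
X'_d=\P\Big(\frac{2t_{d-1}}{y_0},\dots,\frac{2t_{d-1}}{y_{d-2}},1,1\Big).\]

\begin{thmAs}
We have $h^{1,1}(Y)+h^{d-2,1}(Y)\le2H_d$. If $Y$ is a fourfold, then
\[\chi(Y)\le1\,820\,448.\]
In each case equality holds iff $X$ is $X_d$, $X'_d$ or $(X'_d)^*$.
\end{thmAs}

The second bound follows from the first, since for fourfolds
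\[\chi=6(8+h^{1,1}+h^{3,1}-h^{2,1}),\qquad h^{2,1}=\sum_{\dim F=2}l^\circ(F)\,l^\circ(F^*),\]
see \cite{KLRY98,Bat00,SS19}. For the three simplices $h^{2,1}=0$, because one of $F,F^*$ is always
a unimodular simplex.

\begin{thmBs}
We have $(-K_X)^d+(-K_{X^*})^d\le2t_d$. Moreover $(-K_X)^d(-K_{X^*})^d\le t_d^2$, with equality iff
$X\cong X_d$.
\end{thmBs}

\begin{thmCs}
The set of all pairs $(h^{1,1}(Y),h^{d-2,1}(Y))/H_d$ converges to $\mathcal L$ as $d\to\infty$.
\end{thmCs}

\section{Circuits and the Sylvester sequence}

We quote two results, from \cite{Hib94} and \cite[Sect.~2]{AKN15}.

\begin{theorem}\label{known}
Let $K$ be an $n$-dimensional lattice polytope with $l^\circ(K)\ge1$.
\begin{enumerate}
\item Its Ehrhart $h^*$-vector satisfies $h^*_i\ge h^*_1=l(K)-n-1$ for $1\le i<n$. In particular
$\vol(K)\ge n\,l^\circ(K)$ and $\vol(K)\ge2+(n-1)h_1^*$.
\item If $K$ is a simplex whose only interior lattice point is $0$, then $\vol(K)$ and $\vol(K^*)$
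are at most $2t_{n-1}^2$ for $n\ge3$, and at most $9$ for $n\le2$.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $K$ be a lattice polytope whose only interior lattice point is $0$. A \emph{circuit} in $K$ is a
lattice simplex $\sigma=\conv(q_0,\dots,q_n)\subset K$, $n\ge1$, with $0$ in its relative interior.
It is a \emph{vertex circuit} if all $q_i$ are vertices of $K$. Its \emph{weights} are the
barycentric coordinates of $0$, always ordered as $\beta_0\ge\dots\ge\beta_n$. We put
\[\delta_i=\beta_i+\dots+\beta_n,\qquad\pi_i=\beta_0\cdots\beta_{i-1},\qquad
\Delta_i=\{x\in\R^i_{\ge0}:\beta\cdot x\le1\},\]
where $\beta\cdot x=\sum_{a<i}\beta_ax_a$ for $x\in\R^i$.
\end{definition}

Let $K_0\subset K$ be a lattice polytope with $0$ in its interior. Every nonzero lattice point
$q\in K$ is a vertex of a circuit whose other vertices are vertices of $K_0$. To see this, apply
Carath\'eodory's theorem where the ray through $-q$ leaves $K_0$.

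Recall that a decreasing vector $\beta$ is \emph{majorized} by a positive vector $\gamma$ with the
same sum if no partial sum of $\beta$ exceeds that of $\gamma$. Then $\beta$ is a convex combination
of permutations of $\gamma$. Hence $f(\beta)\le f(\gamma)$ for symmetric convex $f$, and
$\prod\beta_i\ge\prod\gamma_i$.

\begin{lemma}\label{weights}
For a circuit of dimension $n$ and $1\le i\le n$ the following holds.
\begin{enumerate}
\item $\delta_i\ge\pi_i$ and $\delta_i\ge1/t_i$. Hence $\beta_i\ge1/((n+1-i)t_i)$.
\item If $\delta_i<1/t_{i-1}$, then $(\beta_0,\dots,\beta_{i-1})$ is majorized by
$(\frac1{y_0},\dots,\frac1{y_{i-2}},\frac1{t_{i-1}}-\delta_i)$.
\item If $i\ge\max(3,n-2)$, then $\pi_i\delta_i\ge1/t_i^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality $\delta_i\ge\pi_i$ is proved in \cite{Ave12}. We use the following lemma
(\cite{IK95}, \cite[Lemma 5.3]{Nil07}): if $z_0\ge\dots\ge z_i\ge0$ have sum one and
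$z_0\cdots z_{a-1}\le z_a+\dots+z_i$ for $1\le a\le i$, then $z_i\ge1/t_i$ and
$z_0\cdots z_i\ge1/t_i^2$.

If $\delta_i\le\beta_{i-1}$, apply it to $(\beta_0,\dots,\beta_{i-1},\delta_i)$. Otherwise
$\delta_i>\delta_{i-1}/2\ge1/t_i$ by induction. This gives (1), and (2) follows. For (3), apply it to
the same numbers after sorting. The new conditions have the form
$\delta_i\pi_a\le\beta_a+\dots+\beta_{i-1}$ with $a<i$. They hold since $\delta_i\le3\beta_{i-1}$ and
$3\pi_a\le3\cdot2^{-a}\le i-a$.
\end{proof}

\begin{lemma}\label{sub}
An $n$-dimensional lattice simplex $T\subsetneq S_n$ has $\vol(T)\le t_n-t_{n-1}$.
\end{lemma}

\begin{proof}
Some vertex $p$ of $T$ is not a vertex of $S_n$, so its barycentric coordinates are at most
$1-1/y_{n-1}$. The volume is convex in each of the other vertices. Moving them to vertices of $S_n$
shows that $\vol(T)/t_n$ is at most one of these coordinates.
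\end{proof}

\begin{proposition}\label{gap}
Let $n\ge4$, and let a circuit of dimension at least $n$ satisfy $t_n\delta_n\le1+1/(y_{n-2}+3)$.
If $K\subset\Delta_n$ is a lattice polytope with $\one$ in its interior, then $K\subset S_n$, and
$y_ae_a\in K$ for all $a<n$.
\end{proposition}

\begin{proof}
Put $\eta_i=t_i\delta_i-1$. For $2\le i<n$ and $0\le\eta\le\min(\eta_i,\frac12)$ we claim
\begin{equation}\label{down}
1+\eta_{i+1}\ge c\,(1+\eta),\qquad\text{where }c=1-\eta/t_{i-1}.
\end{equation}
Let $\delta=(1+\eta)/t_i$. We may assume $\delta_{i+1}<\delta$. Then $(\beta_0,\dots,\beta_i)$ is
majorized by $(\frac1{y_0},\dots,\frac1{y_{i-2}},\frac1{t_{i-1}}-\delta,\delta-\delta_{i+1})$. So
$\delta_{i+1}\ge\pi_{i+1}\ge c(\delta-\delta_{i+1})/t_i$, which gives \eqref{down}.

By descending induction, \eqref{down} yields $\eta_i\le1/(y_{i-2}+3)$ for $4\le i\le n$, then
$\eta_3<\frac18$, and then $\eta_2<\frac12$. In particular $\eta_{i+1}\le1/y_{i-1}$, and therefore
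\begin{equation}\label{up}
(1+t_i-t_{i-1})\,\delta_{i+1}<1/t_i\le\delta_i\qquad(2\le i<n).
\end{equation}

Let $K_i\subset\Delta_i$ be the projection of $K$ to the first $i$ coordinates. From
$\delta_2<\frac14$ and $\beta_0\le\frac12$ we get $\beta_0>\frac38$ and $\beta_1>\frac14$. So
$(3,0),(2,1),(1,2),(0,4)\notin\Delta_2$, and $K_2\subset S_2$.

Suppose $K_i\subset S_i$. The highest point $(\one,1+z)$ of $K_{i+1}$ over $\one$ lies on a facet,
which is the graph of an affine function $g$. This function has values in $\N$ at the vertices of
some $i$-dimensional lattice simplex $T\subset S_i$ lying under the facet. So $z\vol(T)$ is a
positive integer. By \eqref{up}, $z\le\delta_{i+1}/\beta_i<1/(t_i-t_{i-1})$. Lemma \ref{sub} now gives
$T=S_i$ and $z=1/t_i$, so $\beta_i\le t_i\delta_{i+1}$.

We have $y_a\beta_a+g(y_ae_a)\beta_i\le1$ for all $a<i$. If some $g(y_ae_a)$ were positive, then
$\delta_i\ge1/t_i+\beta_i/y_{i-1}$, and
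\[1/t_i\le\delta_{i+1}+(1-1/y_{i-1})\beta_i\le(1+t_i-t_{i-1})\delta_{i+1},\]
against \eqref{up}. Hence all $g(y_ae_a)$ vanish and $g(0)=y_i$. So $K_{i+1}$ lies in $S_{i+1}$ and
contains its nonzero vertices.
\end{proof}

\section{The invariant $h$}

From now on $P\subset M_\R$ is reflexive, $Q=P^*$, and
\[k=d-1,\qquad\tau=t_{d-2}\ge42,\qquad t=t_{d-1}=\tau(\tau+1),\qquad\eps=1/(\tau-1).\]
For $q\in N_\R$ let $x_q=\pro{\cdot}{q}+1$.

\begin{definition}
Let $\Sigma\subset N_\R$ be a lattice polytope with $0$ in its interior. A nonzero lattice point
$m\in\Sigma^*$ takes the value $-1$ on a nonempty face of $\Sigma$. Let $w_\Sigma(m)$ be $0$ if this
face is a vertex, its lattice length if it is an edge, and $1$ otherwise. Put $w_\Sigma(0)=0$ and
$w=w_Q$.
\end{definition}

With this notation, $h(P)=\sum_{m\in P\cap M}w(m)-d$. Let $Z$ be the set of $x\in\N^k$ with at least
two zero coordinates, and put
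\[\Psi(\gamma)=\sum_{x\in Z}(1-\gamma\cdot x)_+\quad(\gamma\in\R^k_{>0}),\qquad
\Psi=\Psi\Big(\frac1{y_0},\dots,\frac1{y_{k-1}}\Big).\]

\begin{example}\label{ex}
Let $S_k$ have $c_1$ lattice points with exactly one zero coordinate and $c_2$ in $Z$. Then
$l(S_k)=c_1+c_2+1$. For $x\in S_k\cap\Z^k$ put $f(x)=t(1-\sum x_a/y_a)$. Over $x$ there are
$2f(x)+1$ lattice points of $S'_d$ and $f(x)+1$ of $S_d$, with one more for $S_d$ if $x=0$. Adding up
$w$ gives
\begin{equation}\label{Hd}
H_d=t\Psi+l(S_k)-d,\qquad h(S'_d)=2t\Psi+c_2+2c_1-d.
\end{equation}
The lattice points of $(S'_d)^*$ are two vertices and those of the slice $S_k^*\cong S_k$, and
$h((S'_d)^*)=c_2+2-d$. The volumes of $S'_d$ and its dual are $2t^2$ and $2t$. So the three
simplices give equality in Theorems A and B.

For $d=5$ one counts $l(S_4)=353$ and $t\Psi=151\,352$. In general, comparing the terms with
$x_0=x_1=0$ with an integral gives $\Psi\ge t/(6(d-2)!)$. Hence
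\begin{equation}\label{psi}
\Psi>2\tau-1\quad\text{for }d\ge5,\qquad\Psi\ge2d\tau\quad\text{for }d\ge6.
\end{equation}
\end{example}

\begin{proposition}\label{mono}
If $\Sigma\subset Q$ is a lattice polytope with $0$ in its interior, then
\[h(P)\le\sum_{m\in\Sigma^*\cap M}w_\Sigma(m)-d.\]
\end{proposition}

\begin{proof}
The quadratic coefficient of the local $h^*$-polynomial of a $d$-dimensional lattice polytope $K$ is
\[\ell_2(K)=l^\circ(2K)-(d+1)l^\circ(K)-\sum_{\dim F=d-1}l^\circ(F).\]
It is monotone under inclusion. For a lattice subdivision of $K$, the local $h^*$-polynomial is the
sum over all cells of their local $h^*$-polynomials times their relative local $h$-polynomials, and
all of these have nonnegative coefficients. See \cite[Thm.~6.1, Lemma 7.12]{KaS16} and
\cite[Sect.~2]{BoKN}. Thus a maximal cell $C$ contributes $\ell_2(C)$ to $\ell_2(K)$. A boundary cell
$F$ of dimension $d-2$ lying in $\nu$ maximal cells has a path with $\nu$ edges as its link. It
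contributes $(\nu-1)l^\circ(F)$ if it lies in a $(d-2)$-face of $K$, and $(\nu-2)l^\circ(F)$
otherwise.

Take $K=\conv(\Sigma^*\cap M)\supset P$. Let $R$ be the set of nonzero lattice points $r\in K$ with
$w_\Sigma(r)=0$. Such an $r$ is negative on just one vertex $q$ of $\Sigma$, so $p+x_q(p)r\in K$ for
all $p\in K\cap M$. If $n\in K^*$ and $\pro rn=-1$, this shows $x_n\ge x_q$ on $K$, whence $n=q$. So
$r$ is interior to a facet of $K$. As $l^\circ(K)=1$ and $l^\circ(2K)\le l(\Sigma^*)$, we get
\begin{equation}\label{l2}
\ell_2(K)\le l(\Sigma^*)-d-1-|R|.
\end{equation}

Now let $F$ be a $(d-2)$-face of $P$ with an interior lattice point $r$. The edge $F^*$ meets $\Sigma$
in a lattice point or lattice segment. Let $q$ be an endpoint of $F^*$ at lattice distance $a\ge1$
from $F^*\cap\Sigma$. Choose a vertex $p\notin F$ of the facet $\Phi_q$ of $P$ dual to $q$. Then
$z=p+ar$ lies in $K$, and $x_q\ge0$ is the only facet inequality of $P$ that $z$ violates. In
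particular $\Phi_q\not\subset\partial K$. The pyramid $\conv(\Phi_q,z)$ contains $\conv(F,p,z)$, which
splits into $a$ cells around $F$. Hence
\[\ell_2(\conv(\Phi_q,z))\ge(a-1)\,l^\circ(F).\]

For given $q$, at most one such face $F$ has $a\ge2$. Indeed, suppose $F_1,F_2$ do, with interior
points $r_1,r_2$. The integral function $r_2$ is $-1$ at $q$ and increases along $F_1^*$, so it is at
least $1$ on $F_1^*\cap\Sigma$. The same holds with the indices exchanged. So $r_1+r_2\ge0$ on all
vertices of $\Sigma$. This forces $r_1+r_2=0$, although its value at $q$ is $-2$.

The polytope $P$ and the pyramids with $a\ge2$ are cells of one regular subdivision of $K$. To obtain
it, lift their vertices by the convex function $\sum_q\max(0,-x_q)$, with $q$ running over the
vertices of $Q$, and lift the other vertices of $K$ higher. If $c$ endpoints of $F^*$ lie outside
$\Sigma$, then $F$ lies in at least $c+1$ maximal cells. So $F$ and its pyramids together contribute
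at least $(\vol(F^*)-\max(1,w_\Sigma(r)))\,l^\circ(F)$. Since
$h(P)=\ell_2(P)+\sum_F(\vol(F^*)-1)l^\circ(F)$, we conclude
$h(P)\le\ell_2(K)+\sum_m(w_\Sigma(m)-1)_+$. Now use \eqref{l2}.
\end{proof}

We treat both invariants at once. Let $(\varphi,\psi)$ be either $(h,\Psi)$ or $(\vol,t)$, and put
\[\hat\varphi=\varphi/(t\psi).\]
Then $\hat\varphi(S_d)\ge1$, and $\psi>2\tau-1$ in both cases.

\begin{lemma}\label{hvol}
If $B\ge\max(t,\vol(P))$, then $\hat\varphi(P)\le\eps B/t$.
\end{lemma}

\begin{proof}
Only $\varphi=h$ needs an argument. Put $V=\vol(P)$ and $W=\sum_{\dim F=d-2}\vol(F)\vol(F^*)$. By
Theorem \ref{known}(1), $h(P)\le h_1^*+W/(d-2)$. The stringy Libgober--Wood identity
\cite[Sect.~5]{BS17} states
\[W=6\sum_ih_i^*(i-d/2)^2-dV/2.\]
For $d=5$ we have $h^*=(1,a,b,b,a,1)$ with $b\ge a$. Then $W=70+22a-2b$, and
$h(P)\le\frac{23}{12}V+24\le2B$. For $d\ge6$ we have $W\le\frac32(d-2)^2V+12(d-1)$, so $h(P)\le2dB$.
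Now use \eqref{psi}.
\end{proof}

\section{Large reflexive polytopes are long}

For primitive $e\in M$, let $\lambda_e(P)$ be the largest real $\lambda$ such that $P$ contains a
segment $[p,p+\lambda e]$. Given a circuit in $Q$, write $x_i=x_{q_i}$. Then $\sum\beta_ix_i=1$, so
$0\le x_i\le1/\beta_i$ on $P$.

\begin{definition}
Let $\Sigma$ be a $d$-dimensional circuit in $Q$. Its \emph{axis} is the primitive vector $\pm e$
orthogonal to $q_0,\dots,q_{k-1}$. Put $u_\Sigma=|\pro e{q_k}|$ and
$v_\Sigma=|\pro e{q_d}|\ge u_\Sigma$, and
\[s_\Sigma=\frac1{u_\Sigma}+\frac1{v_\Sigma}\le2,\qquad
\lambda_\Sigma=\frac1{u_\Sigma\beta_k}=\frac{s_\Sigma}{\delta_k}.\]
The map $(x_0,\dots,x_{k-1})$ projects $\Sigma^*\supset P$ along $e$ onto $\Delta_k$. The fibre over
$x$ has length $\lambda_\Sigma(1-\beta\cdot x)$.
\end{definition}

\begin{lemma}\label{basic}
Let $\sigma$ be a circuit of dimension $n$ in $Q$.
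\begin{enumerate}
\item A lattice segment in $Q$ with endpoint $q_i$ has length at most $1/\beta_i$.
\item Let $\sigma$ be a vertex circuit and $m\in P\cap M$. If $x_i(m)=0$, then $w(m)\le1/\beta_i$.
If $m$ does not vanish on $\sigma$, then $w(m)\le1/\beta_{n-1}\le2t_{n-1}$.
\item $\sum\beta_i|\pro e{q_i}|\le2/\lambda_e(P)$, and for given $e$ some vertex circuit attains
equality.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the segment be $[q_i,q_i+cn']$ with $n'$ primitive. A vertex $p$ of $P$ with
$\pro p{n'}\le-1$ has $c\le x_i(p)\le1/\beta_i$.

(2) The first claim follows from (1). For the second, some $x_i(m)$ is zero. If only $x_n(m)$ is,
then $\beta_n=\sum_{i<n}\beta_i\pro m{q_i}\ge\beta_{n-1}$.

(3) By linear programming duality, $\lambda_e(P)$ is the minimum of $\sum\mu_q$ subject to
$\mu_q\ge0$, $\sum\mu_qq=0$ and $\sum\mu_q|\pro eq|=2$. Here $q$ may run over the vertices or over
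the lattice points of $Q$. The extreme solutions are supported on circuits.
\end{proof}

In the rest of this section $j=d-2$. If $x\in\N^j$ has a zero coordinate and $x_i$ is the first one,
put $\bar w(x)=1/\beta_i$.

\begin{lemma}\label{sum}
For a circuit of dimension $d-1$ or $d$, and $r=1,2$, we have
\[\frac1{\delta_j}\sum_x\bar w(x)\,(1+\delta_j-\beta\cdot x)_+^r\le B_r,\]
summed over all $x\in\N^j$ with a zero coordinate. Here $(B_1,B_2)=(984,575)$ for $d=5$, and
$B_1=B_2=2\tau^2$ for $d\ge6$.
\end{lemma}

\begin{proof}
The value of a convex function at the centre of a unit cube is at most its mean. Hence, for
$\gamma\in\R^n_{>0}$ and $b>0$,
\[\sum_{z\in\N^n}(b-\gamma\cdot z)_+^r\le\frac{r!\,(b+\frac12\sum\gamma_a)^{n+r}}{(n+r)!\,\prod\gamma_a}.\]
Grouping the $x$ by their first zero, we bound the left side of the claim by
\[\frac{r!}{(j+r-1)!}\cdot\frac{\sum_{i<j}b_i^{\,j+r-1}}{\pi_j\delta_j},\qquad
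b_i=1+\delta_j-\frac12\sum_{a<i}\beta_a+\frac12\sum_{i<a<j}\beta_a.\]
For $d\ge6$, use $b_i\le7/4$ and Lemma \ref{weights}(3).

For $d=5$, put $F_2=\sum b_i^4/(\pi_3\delta_3)$ and $F_1=\frac34(1+\sum b_i^4)/(\pi_3\delta_3)$. As
$b^3\le\frac34b^4+\frac14$, it suffices to show $F_1\le5900$ and $F_2\le6900$. Each $F_r^{1/4}$ is a
convex function of $(\beta_0,\beta_1,\beta_2,\delta_3)$ divided by a concave one. So its maximum on a
polytope is attained at a vertex. Our point has coordinate sum one and satisfies three pairs of
inequalities:
\[\beta_0\le\tfrac12,\ \beta_0\ge\beta_1;\qquad\beta_0+\beta_1\le\tfrac56,\ \beta_1\ge\beta_2;\qquad
\delta_3\ge\tfrac1{42},\ 3\beta_2\ge\delta_3.\]
The two inequalities of a pair are never both tight. This leaves eight vertices, with the following
values (rounded up):
\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cc||c|cc}
(\beta_0,\beta_1,\beta_2,\delta_3)&F_1&F_2&(\beta_0,\beta_1,\beta_2,\delta_3)&F_1&F_2\\\hline
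(\frac12,\frac13,\frac17,\frac1{42})&5540&5620&(\frac12,\frac13,\frac1{24},\frac18)&4210&4460\\
(\frac5{12},\frac5{12},\frac17,\frac1{42})&5900&6170&(\frac5{12},\frac5{12},\frac1{24},\frac18)&4470&4860\\
(\frac12,\frac5{21},\frac5{21},\frac1{42})&4850&4980&(\frac12,\frac1{10},\frac1{10},\frac3{10})&3660&4210\\
(\frac{41}{126},\frac{41}{126},\frac{41}{126},\frac1{42})&5170&5670&(\frac16,\frac16,\frac16,\frac12)&5490&6890
\end{array}\]
This proves the claim.
\end{proof}

The next proof starts from a minimal positively spanning set, as in \cite{KS97,BKN22}.

\begin{proposition}\label{long}
If $\hat\varphi(P)\ge0.9$, then $\lambda_e(P)>6\tau$ for some primitive $e\in M$.
\end{proposition}

\begin{proof}
For $\varphi=\vol$ the hypothesis gives $\vol(P)>0.9\tau^4$. For $\varphi=h$ it gives
$h(P)>136\,200$ if $d=5$, and $h(P)>10\tau^3$ if $d\ge6$. Each pair of upper bounds on $h(P)$ and
$\vol(P)$ below contradicts this. The value for $d=5$ is given in brackets.

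Given a vertex circuit of dimension at least $d-1$, call $m\in P\cap M$ \emph{exceptional} if
$x_0(m),\dots,x_{j-1}(m)$ are all positive. The other points satisfy
$w(m)\le\bar w(x_0,\dots,x_{j-1})$ by Lemma \ref{basic}(2), and we sum over them with Lemma
\ref{sum}. An exceptional point satisfies
\[\nu(m):=\sum_{i<j}(x_i(m)-1)+x_j(m)\le\delta_j/\beta_j.\]
A \emph{column} is a fibre of $(x_0,\dots,x_j)$. For $x\in\N^j$ we write $a=1-\beta\cdot x$.

\smallskip
\textbf{Part I:} \emph{There is a $d$-dimensional vertex circuit in $Q$.}

Suppose not. Let $A$ be a minimal set of vertices of $Q$ that positively spans $N_\R$. Let $\sigma$
be a circuit with vertices in $A$, of largest dimension $n<d$. Put $g=2t_{n-1}+1$. Every element of
$A$ is a vertex of a circuit with vertices in $A$. So $w\le g-1$, and the $q\in A$ with $x_q\le g-1$
on $P$ span $N_\R$.

If $n\le2$, this gives $h(P)\le4\cdot5^d$ and $\vol(P)\le d!\,4^d$. Let $3\le n\le d-2$. By Theorem
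\ref{known}, the image of $P$ in $\sigma^*$ has volume at most $2t_{n-1}^2$ and at most $t_{n-1}^2+n$
lattice points. Hence
\[h(P)\le(g-1)(t_{n-1}^2+n)g^{d-n}\ \ [79\,092],\qquad\vol(P)\le d!\,g^{d-n+2}/12.\]
These bounds are largest for $n=d-2$, where $g^2=4\tau+1$. For $d\ge6$ the first one is below
$g^5<\tau^3$.

So $n=d-1$, and $A$ consists of the vertices of $\sigma$ and two more points $q_\pm$. They are
vertices of a second circuit $\sigma'$ with vertices in $A$. One of them has weight at least
$1/(2\tau)$ there. Since $\beta_j\ge\delta_j/2$, Lemma \ref{weights}(3) gives
$\vol(P)\le2d\tau/\pi_k\le4d\tau^3$. To bound $h$, put $L=3t_{d-3}$. If one of $q_\pm$ has weight at
least $1/L$, then columns contain at most $L+1$ lattice points. So at most
$2(L+1)(a+\delta_j)/\delta_j$ points lie over $x\in\N^j$, and
\[h(P)\le2(L+1)B_1+2\tau(L+1)\tbinom{d+1}2\ \ [61\,332].\]
Otherwise, by Lemma \ref{weights}(1), $\sigma'$ has dimension $d-1$ and $q_\pm$ are its last two
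vertices. By symmetry we may then assume that $\sigma$ and $\sigma'$ have the same first $j$
vertices, up to order. At most $(2a/\delta_j+1)(2a'/\delta'_j+1)$ points lie over $x$, where primes
refer to $\sigma'$. Bounding this product by the mean of the two squares gives
\[h(P)\le4\tau B_2+18\tau\tbinom d2\ \ [104\,160].\]

\smallskip
\textbf{Part II:} \emph{Every $d$-dimensional vertex circuit $\Sigma$ has $\lambda_\Sigma>6\tau$.}

Suppose not, and put $\Lambda=\max(\lambda_\Sigma,3\tau)\le6\tau$. Then
$\Lambda\delta_j/\beta_j\le9\tau$. This is clear for $\Lambda=3\tau$. Otherwise
$\delta_k\le2/\Lambda$, so $\beta_j/\delta_j\ge1-2\tau/\Lambda$, and
$\Lambda^2/(\Lambda-2\tau)\le9\tau$. It follows that $\vol(P)\le\Lambda/\pi_k\le9\tau^3$. The number of
lattice points over $x\in\N^j$ is at most
\[\sum_{i\ge0}\big(\Lambda(a-i\beta_j)+1\big)_+\le\frac\Lambda{2\beta_j}\Big(a+\frac1\Lambda+\frac{\beta_j}2\Big)^2
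\le\frac{9\tau}{2\delta_j}(a+\delta_j)^2.\]

There are at most $\binom{d+2}3$ exceptional columns. The one with $\nu=0$ contributes at most
$(\Lambda\delta_j+1)/\beta_j\le12\tau$. The others have length at most
$\lambda_\Sigma\delta_k\le2$, and we claim that $w\le6\tau$ on them. If $x_j(m)=0$, then
$w(m)\le1/\beta_j\le3\tau$. Otherwise we use $w(m)\le1/\beta_k$ for $m\ne0$. If $m$ is the axis, then
$u_\Sigma=1$ and $1/\beta_k=\lambda_\Sigma$. If not, then $\delta_k\ge\beta_j$ and
$1/\beta_k\le2/\delta_k\le6\tau$. Altogether
\[h(P)\le\tfrac92\tau B_2+18\tau\tbinom{d+2}3\ \ [135\,135].\]

\smallskip
\textbf{Part III:} \emph{End of the proof.}

By Part II, every $d$-dimensional vertex circuit has $\delta_k<1/(3\tau)$, so
$\beta_j>\frac23\delta_j>\delta_k$. Hence each nonzero lattice point of $P$ other than its axis has a
zero among $x_0,\dots,x_j$, and satisfies $w\le\frac32\tau$.

Fix such a circuit $\Sigma$, with axis $e$. Let $\sigma$ be a vertex circuit with equality in Lemma
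\ref{basic}(3). If $\sigma$ is $d$-dimensional with axis $\pm e$, then
$\lambda_e(P)=\lambda_\sigma>6\tau$, and we are done. Otherwise $\sigma$ has a vertex outside
$e^\perp$ of weight at least $1/(2\tau)$, so $\lambda_e(P)\le2\tau$. Moreover $w(\pm e)\le2\tau$ if
$\pm e\in P$, by Lemma \ref{basic}(2) or the preceding paragraph applied to $\sigma$. Counting with
$\Sigma$, where now $\nu\le1$, gives $\vol(P)\le3d\tau^3$ and
\[h(P)\le\tfrac32(2\tau+1)B_1+2\tau(2\tau+3d)\ \ [133\,776].\qedhere\]
\end{proof}

\section{Long reflexive polytopes and their duals}

In this section we assume $\lambda:=\lambda_e(P)>6\tau$. Let $\bar P$ be the image of $P$ in
$M_\R/\R e$. Write $\pro eQ=[-v,u]$, with the sign of $e$ chosen so that $u\le v$. Then
$P\cap\R e=[-e/u,e/v]$.

Call a circuit in $Q$ \emph{admissible} if it is not contained in $e^\perp$. It has at least two
vertices outside $e^\perp$, and their weights are at most $1/\lambda$. By Lemma \ref{weights}(1), it is
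therefore $d$-dimensional with axis $\pm e$. By Lemma \ref{basic}(3), $\lambda$ is the minimum of
$\lambda_\Sigma$ over the admissible circuits. We put
\[\xi=\frac\lambda t,\qquad\xi_\Sigma=\frac{\lambda_\Sigma}t,\qquad
\rho_\Sigma=\frac\tau{\tau+1-t\delta_k}.\]
Since $1/t\le\delta_k<1/(3\tau)$ and $t\delta_k=s_\Sigma/\xi_\Sigma$, we have
\begin{equation}\label{rho}
\xi_\Sigma\le s_\Sigma,\qquad1\le\rho_\Sigma\le\tfrac32,\qquad
\rho_\Sigma\xi_\Sigma=\xi_\Sigma+\rho_\Sigma(s_\Sigma-\xi_\Sigma)/\tau.
\end{equation}
As $\beta_{k-1}>\delta_k$, the only positive lattice point of $\Delta_k$ is $\one$. So $0$ is the only
interior lattice point of $\bar P$.

Suppose an edge $[q_a,q_b]$ with $a,b<k$ contains a further lattice point. Replacing $q_a$ or $q_b$ by
it gives a smaller simplex containing $0$, in which $q_k,q_d$ keep their weights. The face with $0$ in
its relative interior is admissible, hence is the whole simplex. Repeating this, we reach a
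\emph{reduced} circuit, in which all these edges have length one. The data
$q_k,q_d,\delta_k,\lambda_\Sigma$ are unchanged.

\begin{proposition}\label{sharp}
Let $\Sigma$ be admissible.
\begin{enumerate}
\item $\hat\varphi(P)\le\xi_\Sigma+\rho_\Sigma\,\eps\,(s_\Sigma+1-\xi_\Sigma)$.
\item Let $\Sigma$ be reduced, $u_\Sigma=1$ and $t\delta_k\le1+3\eps$. Then $(x_0,\dots,x_{k-1})$
identifies $M/\Z e$ with $\Z^k$, and $\bar P$ with a subset of $S_k$ containing all $y_ae_a$. Moreover
\[\varphi(P)\le\varphi(S_d)+(\rho_\Sigma\lambda_\Sigma-t)\psi+0.7\,t.\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\Sigma$ is reduced. Write $\rho=\rho_\Sigma$. By Lemma \ref{weights}(2),
$\beta'=(\beta_0,\dots,\beta_{k-1})$ is majorized by
$(\frac1{y_0},\dots,\frac1{y_{k-2}},\frac1{\rho y_{k-1}})$. So $1/\pi_k\le\rho t$ and
\begin{equation}\label{vol}
\vol(P)\le\rho\lambda_\Sigma t.
\end{equation}
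The function $\Psi(\gamma)$ is symmetric and convex. Also $\gamma_{k-1}\Psi(\gamma)$ is nondecreasing
in $\gamma_{k-1}$, because $z\sum_{i\ge0}(a-iz)_+$ is nondecreasing in $z$. Hence
$\Psi(\beta')\le\rho\Psi$.

We evaluate Proposition \ref{mono} fibre by fibre. Over $x\in Z\cap\Delta_k$ there are at most
$\lambda_\Sigma(1-\beta\cdot x)+1$ lattice points, all with $w_\Sigma=1$. Over $\one$ we have
$w_\Sigma=0$. If $x_i$ is the only zero coordinate of $x$, only the two ends of the fibre contribute.
Each gives at most $1/\beta_i$ by Lemma \ref{basic}(1), and the end $x_k=0$ gives at most $1$ if
$u_\Sigma=1$. Packing unit cubes shows that there are at most $\beta_i/((k-1)!\,\pi_k)$ such $x$, and
that $l(\Delta_k)\le2^k/(k!\,\pi_k)$. As $k\ge4$, we obtain $l(\Delta_k)\le\frac23\rho t$ and
\begin{equation}\label{hb}
h(P)\le\rho\lambda_\Sigma\Psi+l(\Delta_k)+c\cdot\tfrac23\rho t-d,
\end{equation}
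with $c=2$ in general and $c=1$ if $u_\Sigma=1$. Thus $\varphi(P)\le\rho(\lambda_\Sigma\psi+2t)$ for
both invariants. Now (1) follows from \eqref{rho} and $2/\psi\le\eps$.

For (2), note that $3\eps\le1/(y_{k-2}+3)$. Apply Proposition \ref{gap} to $\bar P$ and to
$\conv(\Delta_k\cap\Z^k)$. The points $\one$ and $y_ae_a$ form an affine basis of $\Z^k$, which gives
the first claim. Also $l(\Delta_k)\le l(S_k)$ and $\rho<1.01$. The inequality follows from \eqref{Hd},
\eqref{vol} and \eqref{hb}.
\end{proof}

\begin{proposition}\label{dual}
Let $\Sigma$ be admissible with $\lambda_\Sigma=\lambda$. There are $p_0,\dots,p_{k-1}\in P\cap M$,
linearly independent modulo $e$, numbers $\alpha_i\ge1/(2\tau)$, and an interval
$J\subset[-1/u,1/v]$ of length at least $\xi$, such that
\begin{equation}\label{rel}
\sum_{i<k}\alpha_i(\pro{p_i}n+1)\le1+\theta\pro en\qquad(n\in Q,\ \theta\in J).
\end{equation}
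If $\xi>1$, then $\vol(Q)\le\rho_\Sigma t\,\big(1+\frac1{\xi-1}\big)$.
\end{proposition}

\begin{proof}
Since $\lambda_\Sigma=\lambda$, the longest fibre of $P$ lies over the vertex $\bar p$ of $\bar P$
given by $x_0=\dots=x_{k-1}=0$. Choose a vertex circuit in $\bar P$ through $\bar p$. Evaluating
$1-\beta\cdot x$ shows that $\bar p$ has weight at most $\delta_k<1/(3\tau)$. By Lemma \ref{weights},
this circuit has dimension $k$ and last vertex $\bar p$. Its weights satisfy $\alpha_k\ge1/t$,
$\alpha_{k-1}\ge1/(2\tau)$ and $\alpha_0\cdots\alpha_{k-1}\ge1/(\rho_\Sigma t)$.

Lift the other vertices to vertices $p_i$ of $P$. For $p$ in the fibre over $\bar p$ we have
$\sum_{i<k}\alpha_ip_i+\alpha_kp=\theta e\in P$. Here $\theta$ runs through an interval $J$ of length
$\alpha_k\lambda\ge\xi$. This gives \eqref{rel}.

If $\xi>1$, then $J=[-c,c']$ with $c,c'\le1$ and $c+c'\ge\xi$. By \eqref{rel} and
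$\pro{p_i}n\ge-1$, the polytope $Q$ lies in a bipyramid of volume at most
$(1/c+1/c')/(\alpha_0\cdots\alpha_{k-1})$. Finally $1/c+1/c'\le1+1/(\xi-1)$.
\end{proof}

\section{Proofs of Theorems A,B,C}

Put $\kappa=1.04\,\eps<0.0254$. Suppose $\hat\varphi(P)\ge0.9$. By Proposition \ref{long}, the previous
section applies. Proposition \ref{sharp}(1) gives $\xi_\Sigma\ge0.9-4.5\eps\ge0.79$, hence
$\rho_\Sigma\le1.04$. So every admissible $\Sigma$ satisfies
\begin{equation}\label{main}
\hat\varphi(P)\le\xi_\Sigma+\kappa(s_\Sigma+1-\xi_\Sigma)\le\xi_\Sigma+0.06.
\end{equation}
By Proposition \ref{dual} and Lemma \ref{hvol},
\begin{equation}\label{small}
\hat\varphi(Q)\le\kappa\Big(1+\frac1{\xi-1}\Big)\qquad\text{if }\xi>1.
\end{equation}

\begin{proof}[Proof of Theorems A and B]
Assume $\varphi(P)+\varphi(Q)\ge2\varphi(S_d)$ and $\varphi(P)\ge\varphi(Q)$. Then
$\hat\varphi(P)+\hat\varphi(Q)\ge2$. By Example \ref{ex} it suffices to show that $P\cong S'_d$ or
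$P\cong S_d$. The statement on the product then follows from the inequality of arithmetic and
geometric means.

\smallskip
\textbf{Case I:} $\hat\varphi(Q)<0.9$. \emph{We show $P\cong S'_d$.}

Choose a reduced $\Sigma$ with $\lambda_\Sigma=\lambda$, and put $z=\xi-1$. As $\hat\varphi(P)>1.1$,
\eqref{main} gives $z>0.05$. Adding \eqref{main} and \eqref{small} gives
\[1-z\le\kappa(3-z+1/z).\]
This fails for $z=0.05$ and $z=0.9$, and by convexity in between. So $z>0.9$, and then
$\xi\ge2-3.4\eps$. Since $1/u+1/v\ge\xi$, we get $u=v=1$. Proposition \ref{sharp}(2) applies. As the
longest fibre lies over the vertex $x=0$, we have $\bar P=S_k$.

Let $R_\pm=\{q\in Q\cap N:\pro eq=\pm1\}$. The length of the fibres of $P$ is the minimum of the
integral affine functions $f=x_{q_+}+x_{q_-}$ on $S_k$, where $q_\pm\in R_\pm$. For each of them
$f(0)\ge\lambda$ and
\[2=f(\one)=f(0)/t+\sum_af(y_ae_a)/y_a.\]
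As $3.4\eps<1/y_{k-2}$, we get $f(y_ae_a)=0$ for $a<k-1$. Let $n$ be the largest value of
$f(y_{k-1}e_{k-1})$ that occurs. Then $\lambda=2t-n\tau$, and $R_++R_-$ lies in an arithmetic
progression with $n+1$ terms. So $R_+$ and $R_-$ lie on lines, and $|R_+|+|R_-|\le n+2$. If $n=0$, the
coordinates $(x_0,\dots,x_{k-1},x_{q_+})$ identify $P$ with $S'_d$.

Let $n\ge1$. By \eqref{rho}, $\rho_\Sigma\lambda\le2t-n(\tau-2)$. For the volume, \eqref{vol} and
Proposition \ref{dual} give $\vol(P)\le2t^2-40t$ and $\vol(Q)<3t$, a contradiction. For $h$, we have
$(\tau-2)\Psi\ge1.8t$, so Proposition \ref{sharp}(2) gives $h(P)\le2H_d-1.1\,nt$. It remains to see
that $h(Q)<nt$.

The points of $R_\pm$ lie on faces of $Q$ of dimension at most one, so they have $w_P=1$. The other
lattice points of $Q$ are the $l(S_k)\le\frac23t$ points of $\bar P^*\cong S_k$. A nonzero one defines
a face of $P$ which is the preimage of a face $G$ of $S_k$. Here $G\ne\{0\}$, because the facet dual
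to $\{0\}$ is unimodular. So if the preimage is an edge, then $G$ is a vertex $y_ae_a$ or an edge
$[y_ae_a,y_be_b]$, and the preimage has length at most $n$. Hence $h(Q)\le\frac23nt+n+2<nt$.

\smallskip
\textbf{Case II:} $\hat\varphi(Q)\ge0.9$. \emph{We show $P\cong S_d$.}

Now Section 6 applies to $Q$ as well. We write $\check e,\check\lambda,\check u,\check v$ for its
data. By \eqref{main}, $\lambda\ge0.94t$ and $\check\lambda\ge0.84t$.

\emph{Step 1: $u=\check u=1$ and $v,\check v>0.8t$.}
First we show $v\ge6\tau$. If $\pro e{\check e}\ne0$, this follows from $2v\ge\check\lambda$. Otherwise
some $p_i$ in \eqref{rel} has $\pro{p_i}{\check e}\ne0$. The interval $J$ contains some $\theta$ with
$|\theta|\le0.06$. So $0.84t\le\check\lambda\le2\tau(1+0.06v)$, and again $v\ge6\tau$. Since
$1/u+1/v\ge\xi$, we get $u=1$, that is, $-e\in P$.

The point $e/v$ lies in the relative interior of a simplex $\tilde T$ spanned by vertices of $P$. This
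simplex projects bijectively onto a circuit $T$ in $\bar P$. As $\vol(T)e/v\in M$, the number $v$
divides $\vol(T)$. By Theorem \ref{known}(2), $T$ has dimension $k$. So $C=\conv(\tilde T,-e)$ is a
$d$-dimensional circuit in $P$, hence admissible for $Q$. Its vertex $-e$ has weight
$1/(v+1)<1/(3\tau)$, so it is one of the last two. Therefore $\pro e{\check e}\ne0$.

It follows that $u+v\ge\check\lambda$ and $\check u+\check v\ge\lambda$. Together with
$1/\check u+1/\check v\ge0.84$, this proves Step 1. From here on the situation is symmetric in $P$ and
$Q$.

Call a circuit in $Q$ \emph{deep} if it has a vertex $q$ with $\pro eq=-v$, and likewise in $P$. Deep
circuits exist. They have $u_\Sigma=1$ and $s_\Sigma<1+2/t$, so $\lambda_\Sigma<t+2$.

\emph{Step 2: All deep circuits have $\lambda_\Sigma>t+2-\tau$.}
By \eqref{main}, $\hat\varphi(P)$ and $\hat\varphi(Q)$ are at most $1+2/t+\kappa$. So both are at least
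$1-2/t-\kappa$. Using \eqref{main} again, every deep circuit has
$(1-\kappa)(s_\Sigma-\xi_\Sigma)\le4/t+2\kappa$. Hence
$t\delta_k=s_\Sigma/\xi_\Sigma\le1+3\eps$. After reduction, Proposition \ref{sharp}(2) and \eqref{rho}
give $\bar P\subset S_k$ and
\[\varphi(P)-\varphi(S_d)\le\big(2-(1-\kappa)(t+2-\lambda_\Sigma)\big)\psi+0.7\,t.\]
The same holds for $Q$. If a deep circuit on either side had $\lambda_\Sigma\le t+2-\tau$, the sum of
the two inequalities would give $0\le1.4t-(\tau-6)\psi$. This is false since $\psi>2\tau-1$.

\emph{Step 3: $T=\bar P=S_k$ and $v=t$.}
Take a vertex $p_-$ of $P$ with $\pro{p_-}{\check e}=-\check v$. Complete it by vertices of $C$ to a
deep circuit $\check\Sigma$. Its last two vertices $p_+,p_-$ have weights $\alpha$ and
$\alpha/\check v$, where $\alpha=1/\lambda_{\check\Sigma}$. Its first $k$ vertices lie in
$\check e^\perp$. So they differ from $-e$ and project onto the vertices of a facet of $T$.

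Let $f$ be the signed lattice distance from this facet, positive on $T$, viewed as a function on
$M_\R$. Then $f(p_+)\le\vol(T)$ and $f(p_-)\le\vol(\bar P)\le t$. At the origin of $M$ we have $f\ge1$,
so $1\le\alpha(\vol(T)+t/\check v)$. By Step 2, $\vol(T)>t-\tau$, and Lemma \ref{sub} gives $T=S_k$.
Since $v>0.8t$ divides $\vol(T)=t$, we get $v=t$.

\emph{Step 4: Conclusion.}
Let $\Sigma$ be a reduced deep circuit in $Q$. The coordinates $(x_0,\dots,x_k)$ identify $M$ with
$\Z^d$, and on $P$ we have $0\le x_k\le g:=\lambda_\Sigma(1-\sum_{a<k}\beta_ax_a)$. The graph of $g$
contains $e/v$, hence $\tilde T$. So $g$ has values in $\N$ at the vertices of $S_k$, and
\[1+1/t=g(\one)=\lambda_\Sigma/t+\sum_ag(y_ae_a)/y_a.\]
By Step 2 the last sum is less than $\tau/t=1/y_{k-1}$, so it vanishes. Thus $P$ lies in a copy of
$S_d$ with the same interior point. By symmetry so does $Q$. Hence $P$ also contains a copy of
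$S_d^*\cong S_d$. Comparing volumes gives $P\cong S_d$.
\end{proof}

\begin{proof}[Proof of Theorem C]
As $\hat\varphi(S_d)\to1$, we may consider the points $(\hat\varphi(P),\hat\varphi(Q))$. By
\eqref{main}, $\hat\varphi(P)\le2+3\kappa$. If $\hat\varphi(P)\ge1+3\kappa+\sqrt\kappa$, then
$\xi\ge1+\sqrt\kappa$, and \eqref{small} gives $\hat\varphi(Q)\le\kappa+\sqrt\kappa$. So every point
lies within $O(\sqrt\kappa)$ of $\mathcal L$.

For the converse we stack a polygon on a vertex of $S_{d-2}$. For $d=4$ this construction appears in
\cite{HT19}. Given a polygon $G\subset\R^2$ with $0$ in its interior, put
\[P(G)=\conv\big(\{(y_ae_a-\one,0):a<d-2\}\cup(\{-\one\}\times G)\big)\subset\R^{d-2}\times\R^2.\]
Its dual is the convex hull of the points $(e_a^*,0)$ and of $\{q\}\times\tau G^*$, where
$q=-\sum(\tau/y_a)e_a^*$. The lattice isomorphism $e_a^*\mapsto y_ae_a-\one$ sends $q$ to $-\one$. So
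$P(G)^*\cong P(\tau G^*)$. For integers $6\le a,b\le\tau$ let
\begin{align*}
G_{a,b}&=\conv\{(1,0),\,(0,-\tau),\,(-\tau,-(a+1)\tau),\,(-\tau,1),\,(-b,1)\},\\
G_a&=\conv\{(1,0),\,(0,-\tau),\,(-\tau,-(a+1)\tau),\,(-\tau,t)\}.
\end{align*}
Then $\tau G_{a,b}^*=G_{b,a}$ and $\tau G_a^*=\conv\{(1,0),(-\tau,\pm1),(-a,1)\}$. So $P(G_{a,b})$ and
$P(G_a)$ are reflexive.

Let $P$ be one of them, and let $e$ be the last basis vector. Then $\bar P\cong S_k$, and the longest
fibre lies over the vertex $0$ of $S_k$. Its length $\lambda$ is $(a+1)\tau+1$ or $t+(a+1)\tau$,
respectively. By concavity, the fibre over $x\in S_k$ has length at least $\lambda(1-\sum x_i/y_i)$.
Since $w\ge1$ over $Z$, this gives $\varphi(P)\ge\lambda\psi-t$. With Proposition \ref{sharp}(1) we get
$\hat\varphi(P)=\lambda/t+O(\eps)$.

So the polytopes $P(G_{a,b})$ give the points $(a/\tau,b/\tau)$ up to $O(\eps)$, and these become dense
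in the square. By \eqref{small}, the polytopes $P(G_a)$ and their duals give points that become dense
in the rest of the two segments.
\end{proof}

\end{document}
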